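\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vcyc}{\mathcal{VC}yc}
\newcommand{\dress}{\mathcal{D}r}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rr}{rr}
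\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Ad}{Ad}

\title{Transfer reducibility of poly-$\ZZ$-groups and of discrete linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We prove that every virtually poly-$\ZZ$-group is combinatorially transfer reducible with respect to its virtually cyclic subgroups, and that every finitely generated discrete subgroup of $GL_n(\RR)$ is strictly transfer reducible with respect to the same family. It follows that the Farrell--Jones Conjecture holds for all discrete subgroups of virtually connected Lie groups. We also show that the depth bound in Winges' criterion for transfer reducibility can be weakened to a rank bound, but cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ satisfies the $K$-theoretic Farrell--Jones Conjecture if the assembly map
\[
 H^\Gamma_*(E_{\vcyc}\Gamma;\KK^{-\infty}_\cA) \to K_*(\cA *_\Gamma \Gamma/\Gamma)
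\]
is bijective for every additive $\Gamma$-category $\cA$. There are analogues in $L$-theory and in $A$-theory, and we always mean the versions with coefficients. The known cases include hyperbolic and ${\rm CAT}(0)$-groups \cite{BLR, BL, We1}, virtually poly-$\ZZ$-groups \cite{BFL}, virtually solvable groups \cite{We2, KUWW}, subgroups of $GL_n(\ZZ)$ \cite{BLRR}, and lattices in virtually connected Lie groups \cite{BFL, KLR}. For arbitrary discrete subgroups of such Lie groups, we know only of partial results. These include split injectivity \cite{BR} and the rigidity theorems of Farrell and Jones for torsion-free discrete subgroups of $GL_n(\RR)$ \cite{FJ}.

Two criteria underlie most of the proofs: transfer reducibility and the Farrell--Hsiang condition. Winges \cite{Wi} connected them by showing that a Dress--Farrell--Hsiang group is combinatorially transfer reducible if the finite quotients involved have bounded depth. He checked this hypothesis for crystallographic and irreducible special affine groups, relative to families which are in general larger than $\vcyc$. The conjecture for virtually poly-$\ZZ$-groups then follows from its inheritance properties. This does not decide whether these groups are themselves transfer reducible with respect to $\vcyc$, nor whether the depth bound is needed. Later work \cite{UW, KUWW, BKW} treats conditions of Dress--Farrell--Hsiang type as separate criteria.

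We answer both questions, and we go beyond the solvable case. The definitions are recalled in \S\ref{sec_dfh}.

\begin{theorem}\label{thm_poly}
 Every virtually poly-$\ZZ$-group is combinatorially transfer reducible with respect to $\vcyc$, with transfer spaces of bounded dimension.
\end{theorem}

\begin{theorem}\label{thm_discrete}
 Every finitely generated discrete subgroup of $GL_n(\RR)$ is strictly transfer reducible with respect to $\vcyc$. The dimension bound depends only on $n$.
\end{theorem}

\begin{corollary}\label{cor_fjc}
 Every discrete subgroup of a virtually connected Lie group satisfies the Farrell--Jones Conjecture in $K$-, $L$- and $A$-theory, with coefficients and finite wreath products.
\end{corollary}

\begin{theorem}\label{thm_criterion}
 A Dress--Farrell--Hsiang group of bounded reduced rank with respect to a family $\cF$ is combinatorially transfer reducible with respect to $\cF$. Without the bound on the reduced rank, this statement is false.
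\end{theorem}

Theorems \ref{thm_poly} and \ref{thm_discrete} are proved together, without the case analysis of \cite{BFL, Wi}. The main point is to choose the finite quotient last. We first construct contracting maps for all subgroups of finite index at once, so that the vertex stabilisers come, up to conjugacy, from one finite list. Then we pick a finite quotient in which only the virtually cyclic groups on the list can have their image in the Dress family.

The first step requires long thin covers of flow spaces whose thickness does not depend on the injectivity radius. Long thin covers go back to Farrell and Jones and to \cite{BLR2}. The idea of combining doubling along the flow with general position is taken from \cite{KR, Ba2}; see \cite{HW, EFR, CJMST} for related results on actions of nilpotent and polycyclic groups. What we add is a quantitative general position argument which needs neither cocompactness nor freeness. Finite quotients and flows have been combined before, for instance in \cite{We2, KUWW}.

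Discreteness is essential to our argument, so we do not obtain the conjecture for all linear groups. Moreover, our transfer spaces vary with the required control. Bartels' question \cite{Ba3} about a single finitely $\vcyc$-amenable action on a Euclidean retract is therefore not answered here.

In \S\ref{sec_dfh} we extend Winges' criterion. The covers are built in \S\ref{sec_long} and \S\ref{sec_satake}. Theorems \ref{thm_poly} and \ref{thm_discrete} and Corollary \ref{cor_fjc} are proved in \S\ref{sec_linear}, and \S\ref{sec_example} contains the counterexample of Theorem \ref{thm_criterion}. The appendix proves the dimension estimate in Oliver's theorem which is used in \S\ref{sec_dfh}.

\section{A parametrised Farrell--Hsiang condition}\label{sec_dfh}

As in \cite{Wi}, the stabiliser of a simplex in a \emph{$\Gamma$-simplicial complex} is required to fix that simplex pointwise. Simplicial complexes carry the $\ell^1$-metric $\norm{y-y'}$. The letter $S$ always denotes a finite symmetric subset of $\Gamma$ containing $1$. A map $f$ is \emph{$S$-equivariant up to $\epsilon$} if $\norm{f(sx)-sf(x)} \leq \epsilon$ for all $x$ and all $s \in S$.

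The \emph{Dress family} $\dress$ consists of the finite groups $D$ which have a series $P \unlhd H \unlhd D$ with $H/P$ cyclic and with $P$ and $D/H$ of prime power order. It is closed under subgroups and quotients. Its members are solvable and have non-cyclic Sylow subgroups for at most two primes.

For a finite group $F$, let $\rk(F)$ be the largest $r$ such that $(\ZZ/p)^r$ is a subquotient of $F$ for some prime $p$. This invariant is subadditive in extensions. The \emph{reduced rank} is $\rr(F) := \rk(F/\Fit(F))$, where $\Fit(F)$ is the largest nilpotent normal subgroup. It is at most the depth of $F$, that is, the maximal length of a chain of subgroups.

\begin{definition}
 Let $\Gamma$ be a finitely generated group and $\cF$ a family of subgroups.

 Call $\Gamma$ \emph{strictly transfer reducible} with respect to $\cF$ if there is $\nu$ such that for all $S$ and $\epsilon>0$ there are
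 \begin{itemize}
  \item a compact contractible polyhedron $X$ of dimension at most $\nu$ on which $\Gamma$ acts by homeomorphisms,
  \item a $\Gamma$-simplicial complex $E$ of dimension at most $\nu$ with isotropy in $\cF$, and
  \item a continuous map $X \to E$ which is $S$-equivariant up to $\epsilon$.
 \end{itemize}
 Call $\Gamma$ \emph{combinatorially transfer reducible} if the same holds with $X$ a finite contractible $\Gamma$-simplicial complex of any dimension.

 Let $\Lambda \leq \Gamma$, let $X$ be a $\Gamma$-space, and let $E$ be a $\Lambda$-simplicial complex. A continuous map $f \colon \Gamma \times X \to E$ is \emph{$(S,\epsilon)$-contracting} if it is equivariant for the diagonal $\Lambda$-action and $\norm{f(gs,x)-f(g,x)} \leq \epsilon$ for all $g \in \Gamma$, $s \in S$ and $x \in X$.

 Call $\Gamma$ a \emph{Dress--Farrell--Hsiang group} with respect to $\cF$ if there is $N$ such that for all $S$ and $\epsilon>0$ there is a finite quotient $\pi \colon \Gamma \twoheadrightarrow F$ with the following property. For every $D \leq F$ in $\dress$, there is an $(S,\epsilon)$-contracting map from $\Gamma = \Gamma \times \mathrm{pt}$ to a $\pi^{-1}(D)$-simplicial complex of dimension less than $N$ with isotropy in $\cF$. We add \emph{of bounded reduced rank} if $\rr(F)$ can be bounded independently of $S$ and $\epsilon$.
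\end{definition}

In each case it suffices to consider one generating set $S$. The next theorem replaces the bound of \cite[Cor.~2.10]{Wi}, which is superexponential in the depth. It is proved in the appendix.

\begin{theorem}\label{thm_oliver}
 For every finite group $F$ there is a finite contractible $F$-simplicial complex with isotropy in $\dress$ and of dimension at most $2\rr(F)+8$.
\end{theorem}

The following is the construction of \cite[Thm.~3.3]{Wi} with an additional parameter.

\begin{proposition}\label{prop_resolve}
 Let $X$ be a $\Gamma$-space, let $\pi \colon \Gamma \twoheadrightarrow F$ be a finite quotient, and let $Z$ be a finite $F$-simplicial complex with isotropy in $\dress$. Suppose that for each $D \leq F$ in $\dress$ there is an $(S,\epsilon)$-contracting map $f_D \colon \Gamma \times X \to E_D$ to a $\pi^{-1}(D)$-simplicial complex of dimension less than $N$ with isotropy in $\cF$.

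 Then there is a $\Gamma$-simplicial complex $E$ of dimension less than $(\dim Z+1)N$ with isotropy in $\cF$, and a continuous map $Z \times X \to E$ which is $S$-equivariant up to $\epsilon$.
\end{proposition}
\begin{proof}
 Choose representatives $z_i$ of the orbits of vertices of $Z$, with stabilisers $D_i \leq F$. The complex $\coprod_i \Gamma \times_{\pi^{-1}(D_i)} E_{D_i}$ maps to the vertex set of $Z$ by $[g,y] \mapsto gz_i$. Let $E_z$ be the fibre over $z$. Define the simplices of $E$ to be the unions $\bigcup_{z \in \sigma} \sigma_z$, where $\sigma$ is a simplex of $Z$ and $\sigma_z$ is a simplex of $E_z$. This complex has the required dimension and isotropy.

 For $z = gz_i$, put $f_z(x) := [g, f_{D_i}(g^{-1},g^{-1}x)] \in E_z$. This is independent of the choice of $g$ because $f_{D_i}$ is equivariant. For $s \in S$, the points
 \[
  f_{sz}(sx) = [sg, f_{D_i}(g^{-1}s^{-1},g^{-1}x)] \quad\text{and}\quad sf_z(x) = [sg, f_{D_i}(g^{-1},g^{-1}x)]
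 \]
 have distance at most $\epsilon$. Hence $(\sum_z t_z z, x) \mapsto \sum_z t_z f_z(x)$ is the desired map.
\end{proof}

Taking $X$ to be a point and $Z$ as in Theorem \ref{thm_oliver} proves the first half of Theorem \ref{thm_criterion}.

\section{Long covers of uniform thickness}\label{sec_long}

Set $G := GL_n(\RR)$ and fix a decomposition $n = n_1 + \dots + n_r$ into positive integers. Let $K := O(n_1) \times \dots \times O(n_r)$. Let $A \cong \RR^r$ be the group of block diagonal matrices with positive scalar blocks, and let $U$ be the group of block upper triangular matrices with identity diagonal blocks. Write $Q_R \subset A$ for the cube $[-R,R]^r$.

Fix a $G$-invariant Riemannian metric on the connected manifold $G/K$. For a discrete subgroup $\Lambda \leq G$, give $M_\Lambda := \Lambda \backslash G/K$ the quotient metric $d$. Since $A$ centralises $K$, it acts on $M_\Lambda$ from the right. The \emph{multiplicity} of a collection of sets is the maximal number of members with a common point.

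\begin{proposition}\label{prop_long}
 For every $R>0$ there are $\delta, b > 0$ with the following property. For every discrete $\Lambda \leq G$, the space $M_\Lambda$ has an open cover of multiplicity at most $4^n(2n^2+1)$ by sets of diameter at most $b$, such that the open $\delta$-neighbourhood of each set $xQ_R$ lies in some member.
\end{proposition}
\begin{proof}
 Write $M := M_\Lambda$ and $\kappa := n^2$. All constants below are independent of $\Lambda$.

 The action of $A$ on $G/K$ commutes with the transitive isometric action of $G$. So there is $c \geq 1$ such that each $a \in Q_{2R}$ acts on $M$ by a $c$-Lipschitz map which moves points by at most $c$. Lifting to $G/K$ and comparing volumes shows that, for $0<t \leq 1$, a $t$-separated subset of a $\rho$-ball in $M$ has at most $C(\rho)t^{-\kappa}$ points.

 Let $\Sigma \subset M$ be a maximal $1$-separated set, and put $\ell := 4+c$. Let $m$ be a constant which bounds the number of points of $\Sigma$ in a closed $2\ell$-ball. Colour $\Sigma$ with the colours $1,\dots,m$ so that distinct points at distance at most $2\ell$ have distinct colours. Write $z' \prec z$ if $z'$ has smaller colour than $z$.

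 For a continuous function $u$ on $M$, set $u^{[s]}(x) := \max_{a \in Q_s} u(xa)$. We will choose constants $\frac12 \geq \tau_1 \geq \dots \geq \tau_m > 0$, and a number $\xi_z \in [\tau_j,2\tau_j]$ for each $z \in \Sigma$ of colour $j$. Given these, define by induction on the colour
 \begin{equation}\label{eq_u}
  u_z(x) := \xi_z + \min\big( \{2-d(x,z)\} \cup \{ -u_{z'}^{[R]}(x) \mid z' \prec z \} \big), \qquad v_z := u_z^{[R/2]}.
 \end{equation}
 Whatever the choices, we have $u_z^{[s]} \leq 3+c-d(\cdot,z)$ for $s \leq 2R$. In particular, the minimum exists, and $v_z(x) \geq -1$ implies $d(x,z) \leq \ell$. All the functions $u_z^{[s]}$ with $s \leq 2R$ are $L$-Lipschitz, where $L := c^m$. Note also that $v_z - \xi_z$ depends only on the choices made for smaller colours.

 \emph{General position.} We claim that the choices can be made so that the following holds.
 \begin{itemize}
  \item[$(*)$] For all $x \in M$ and all $j$, at most $2\kappa$ points $z$ of colour less than $j$ satisfy $\abs{v_z(x)} \leq 2\tau_j$.
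 \end{itemize}
 Let $t$ range over $1,\frac12,\frac14,\dots$, and fix a maximal $\frac{t}{2L}$-separated set $Y_t \subset M$. There is a constant $C_0$ such that each closed $\ell$-ball contains at most $C_0t^{-\kappa}$ points of $Y_t$. Recursively, let $t_j$ be the largest $t$ with $C_{j-1}t^{1/2}<1$, and set
 \[
  \tau_j := t_j/4, \qquad C_j := 2^{m+3}C_{j-1}/\tau_j.
 \]
 For a finite non-empty set $I \subset \Sigma$, let $\mu_I(t)$ be the number of $y \in Y_t$ with $\abs{v_z(y)} \leq t$ for all $z \in I$. We choose the $\xi_z$ colour by colour so that
 \begin{equation}\label{eq_count}
  \mu_I(t) \leq C_j\, t^{\abs{I}/2-\kappa} \quad \text{for all $t$ and all $I$ whose colours are at most $j$.}
 \end{equation}
 Suppose that this has been done for the colours less than $j$. If $I$ contains two points at distance more than $2\ell$, then $\mu_I(t)=0$. So it suffices to treat each $z$ of colour $j$ separately, and to consider the sets $I \cup \{z\}$, where $I$ is a possibly empty set of points $z' \prec z$ within distance $2\ell$ of $z$. There are at most $2^m$ such $I$.

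 A point counted by $\mu_{I \cup \{z\}}(t)$ lies in the $\ell$-ball around $z$ and satisfies the conditions imposed by $I$. There are at most $C_{j-1}t^{\abs{I}/2-\kappa}$ such points in $Y_t$, also when $I$ is empty. If $\xi_z$ is uniformly distributed in $[\tau_j,2\tau_j]$, then each of them is counted with probability at most $2t/\tau_j$. Therefore
 \[
  \mathbb{E}\Big( \sum_I \sum_t t^{\kappa-(\abs{I}+1)/2}\mu_{I \cup \{z\}}(t) \Big) \leq 2^m \cdot \frac{2C_{j-1}}{\tau_j} \sum_t t^{1/2} \leq C_j.
 \]
 Choosing $\xi_z$ so that the double sum is at most $C_j$ establishes \eqref{eq_count}.

 Now suppose that $(*)$ fails for $x$ and $j$, and let $I$ consist of $2\kappa+1$ offending points. A point of $Y_{t_j}$ within distance $\frac{t_j}{2L}$ of $x$ is counted by $\mu_I(t_j)$. This gives the contradiction $1 \leq \mu_I(t_j) \leq C_{j-1}t_j^{1/2} < 1$.

 \emph{The cover.} Put $V_z := \{ x \mid u_z^{[2R]}(x)>0 \}$. This is an open set of diameter at most $b := 2\ell$. Given $x \in M$, pick $z \in \Sigma$ with $d(x,z) \leq 1$. By \eqref{eq_u}, either $u_{z'}^{[R]}(x) \geq \tau_m/2$ for some $z' \prec z$, or $u_z(x) \geq \tau_m/2$. In both cases there is $w \in \Sigma$ with $u_w^{[R]}(x) \geq \tau_m/2$. Then $u_w^{[2R]} \geq \tau_m/2$ on $xQ_R$. So $V_w$ contains the open $\delta$-neighbourhood of $xQ_R$ for $\delta := \tau_m/(2L)$.

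 \emph{The multiplicity.} Suppose that $v_z(x)>0$ for $2\kappa+2$ points $z$. These lie within distance $\ell$ of $x$, so their colours are distinct. Let $z$ be the one with the largest colour $j$, and choose $y \in xQ_{R/2}$ with $u_z(y)>0$. Since $xQ_{R/2} \subset yQ_R$, formula \eqref{eq_u} shows that each of the other points $z'$ satisfies
 \[
  0 < v_{z'}(x) \leq u_{z'}^{[R]}(y) < \xi_z \leq 2\tau_j.
 \]
 This contradicts $(*)$. Thus the sets $\{v_z>0\}$ have multiplicity at most $2\kappa+1$. As $Q_{2R}$ is a union of $4^r$ translates of $Q_{R/2}$, the sets $V_z$ have multiplicity at most $4^r(2\kappa+1)$.
\end{proof}

\section{Covers of the Satake compactification}\label{sec_satake}

Let $\Gamma$ act on a compact metric space $X$. For a subgroup $\Lambda \leq \Gamma$ of finite index, give $\Omega_\Lambda := (\Lambda \backslash \Gamma) \times X$ the right $\Gamma$-action $(\Lambda g,x)s := (\Lambda gs, s^{-1}x)$. For $T \subset \Gamma$, call a subset of $\Omega_\Lambda$ \emph{$T$-bounded} if it lies in $\{\Lambda gt \mid t \in T\} \times X$ for some $g \in \Gamma$.

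\begin{definition}
 The action is \emph{$N$-coverable} if for every $S$ there is a finite set $T \subset \Gamma$ with the following property. For every $\Lambda$ of finite index, $\Omega_\Lambda$ has a cover of multiplicity at most $N$ by $T$-bounded open sets, such that each set $\omega S$ with $\omega \in \Omega_\Lambda$ lies in some member.
\end{definition}

The content of this definition is that $T$ does not depend on $\Lambda$.

\begin{lemma}\label{lem_maps}
 Suppose that the action is $N$-coverable. For all $S$ and $\epsilon>0$ there is a finite set $T' \subset \Gamma$ with the following property. For every $\Lambda$ of finite index, there is an $(S,\epsilon)$-contracting map $\Gamma \times X \to E_\Lambda$, where $E_\Lambda$ is a $\Lambda$-simplicial complex of dimension less than $N$ in which each vertex stabiliser is conjugate in $\Gamma$ to a group generated by a subset of $T'$.
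\end{lemma}
\begin{proof}
 Choose an integer $k \geq 4N/\epsilon$. Let $T$ be the set provided for $S^k$, and put $T' := TST^{-1}$. Given $\Lambda$, take the corresponding cover. By compactness, there are finitely many members $V$ and continuous functions $\psi_V \colon \Omega_\Lambda \to [0,1]$ such that $\max_V \psi_V = 1$ and $\psi_V$ vanishes outside the open set $\{\omega \mid \omega S^k \subset V\}$. Put
 \[
  \phi_V(\omega) := \max \{ (1-j/k)\psi_V(\omega\gamma) \mid 0 \leq j \leq k,\ \gamma \in S^j \}.
 \]
 Then $\phi_V$ vanishes outside $V$, we have $\max_V \phi_V = 1$, and $\abs{\phi_V(\omega s)-\phi_V(\omega)} \leq 1/k$ for $s \in S$.

 Let $g_V \in \Gamma$ witness that $V$ is $T$-bounded, and let $H_V$ be the group generated by $\Lambda \cap g_VT'g_V^{-1}$. If $g = \lambda g_Vt$ with $\lambda \in \Lambda$ and $t \in T$, put $e_V(g) := \lambda H_V$. If also $gs = \lambda' g_Vt'$ with $s \in S$, then $\lambda^{-1}\lambda' = g_V\, ts(t')^{-1}g_V^{-1} \in H_V$. So $e_V$ is well-defined and $\Lambda$-equivariant, and $e_V(g) = e_V(gs)$ whenever both sides are defined.

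 Let $E_\Lambda$ have the vertex set $\coprod_V \Lambda/H_V$. Its simplices are the sets of at most $N$ vertices which belong to distinct $V$. Define
 \[
  \Phi(g,x) := \sum_V \phi_V(\Lambda g, g^{-1}x) \cdot e_V(g).
 \]
 This vector has at most $N$ non-zero entries and has norm at least $1$. Moreover, $\norm{\Phi(gs,x)-\Phi(g,x)} \leq 2N/k$ for $s \in S$. Hence $\Phi/\norm{\Phi}$ is $(S,4N/k)$-contracting.
\end{proof}

Let $X_n$ be the maximal Satake compactification of the symmetric space $G/\RR_{>0}O(n)$. We use the following standard description, see \cite[Ch.~I.4]{BJ}. A point of $X_n$ is a flag in $\RR^n$ together with an inner product up to scaling on each successive quotient, and $G$ acts continuously in the evident way. The orbits are the spaces $G/KAU$, one for each of the $2^{n-1}$ decompositions of $n$. They can be enumerated so that $O_1 \cup \dots \cup O_j$ is closed for every $j$. The space $X_n$ is homeomorphic to a closed ball \cite[Thm.~1.1]{KL}. Fix a metric on it.

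\begin{theorem}\label{thm_coverable}
 Set $N_n := 2^{n-1}4^n(2n^2+1)$. The action of every discrete subgroup $\Gamma \leq G$ on $X_n$ is $N_n$-coverable.
\end{theorem}
\begin{proof}
 Fix $S$. Let $C$ be a compact subset of an orbit $O = G/KAU$. We claim that there are an open neighbourhood $C^+$ of $C$ in $X_n$ and a finite set $T \subset \Gamma$ with the following property. For every $\Lambda$ there is a collection of $T$-bounded open subsets of $\Omega_\Lambda$, of multiplicity at most $4^n(2n^2+1)$, such that $\omega S$ lies in some member whenever $\omega \in (\Lambda \backslash \Gamma) \times C^+$.

 The theorem follows by applying the claim successively to the compact sets
 \[
  C_j := (O_1 \cup \dots \cup O_j) \setminus (C_1^+ \cup \dots \cup C_{j-1}^+) \subset O_j,
 \]
 which do not depend on $\Lambda$, and taking the union of the resulting collections.

 The bundle $G/K \to O$ has the contractible fibre $KAU/K \cong AU$, so it has a continuous section $\sigma$. Let $x \in C$ and $s \in S$, and write $\sigma(x) = hK$. The point $s\sigma(s^{-1}x)$ also lies over $x$, so
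 \[
  s\sigma(s^{-1}x) = hauK \qquad\text{with } a \in A,\ u \in U.
 \]
 As $x$, $s$ and $h$ vary, $a$ and $u$ stay in compact sets. Choose $R$ so that all these $a$ lie in $Q_R$, and take $\delta$ and $b$ from Proposition \ref{prop_long}. Conjugation by suitable elements of $A$ contracts $U$. Hence there is $a_0 \in A$ with $d(a_0^{-1}ua_0K,K)<\delta/2$ for all these $u$. Put $C' := SC \subset O$. Choose $\eta>0$ so that $d(\sigma(x)a_0,\sigma(x')a_0)<\delta/2$ whenever $x,x' \in C'$ have distance at most $2\eta$. Define
 \begin{align*}
  C^+ &:= \{ y \in X_n \mid \text{there is $x \in C$ with $d(s^{-1}y,s^{-1}x)<\eta$ for all $s \in S$} \},\\
  T &:= \{ \gamma \in \Gamma \mid \operatorname{dist}(\gamma\sigma(C')a_0, \sigma(C')a_0) \leq b \}.
 \end{align*}
 The set $T$ is finite because $\Gamma$ is discrete.

 Now let $\Lambda$ be given, and consider
 \[
  \theta \colon (\Lambda \backslash \Gamma) \times C' \to M_\Lambda, \qquad (\Lambda g,x) \mapsto \Lambda g\sigma(x)a_0.
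 \]
 For each member $V$ of the cover from Proposition \ref{prop_long}, let $\widetilde V$ be the set of all $(\Lambda g,y) \in \Omega_\Lambda$ such that $\theta(\Lambda g,x') \in V$ for every point $x' \in C'$ nearest to $y$. These sets are open since $C'$ is compact. Their multiplicity is at most that of the sets $V$, and they are $T$-bounded since $V$ has diameter at most $b$.

 Let $\omega = (\Lambda g,y)$ with $y \in C^+$, and let $x \in C$ be as in the definition of $C^+$. Choose $V$ containing the $\delta$-neighbourhood of $\theta(\Lambda g,x)Q_R$. For $s \in S$, the point
 \[
  \theta(\Lambda gs,s^{-1}x) = \Lambda ghaua_0K = \Lambda gha_0a\,(a_0^{-1}ua_0)K
 \]
 has distance less than $\delta/2$ from $\theta(\Lambda g,x)a$. Any point $x' \in C'$ nearest to $s^{-1}y$ lies within $2\eta$ of $s^{-1}x$, so $\theta(\Lambda gs,x') \in V$. Thus $\omega S \subset \widetilde V$.
\end{proof}

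\begin{corollary}\label{cor_point}
 If $\Gamma \leq G$ is discrete and virtually solvable, then its action on a point is $N$-coverable for some $N$.
\end{corollary}
\begin{proof}
 By the Lie--Kolchin Theorem, a subgroup $\Gamma_0$ of finite index is triangularisable over $\CC$. Each composition factor of the $\Gamma_0$-module $\RR^n$ is therefore either $\RR$ or $\CC$, with an action by scalars. So $\Gamma_0$ fixes a point of $X_n$, and $\Gamma$ has a finite orbit $O \subset X_n$. Restrict the covers of Theorem \ref{thm_coverable} to $(\Lambda \backslash \Gamma) \times O$ and project their members to $\Lambda \backslash \Gamma$. The resulting covers have multiplicity at most $N_n\abs{O}$.
\end{proof}

\section{Transfer reducibility of discrete linear groups}\label{sec_linear}

It remains to find the finite quotients. We use three facts about a finitely generated subring $B \subset \CC$.
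\begin{itemize}
 \item The group $B^*$ is finitely generated \cite[Ch.~2, \S 7]{La}.
 \item The ring $B$ embeds into the $l$-adic integers $\ZZ_l$ for infinitely many primes $l$ \cite{Ca}.
 \item In a finite abelian extension of the fraction field of $B$, every element of the Galois group is the Frobenius element of an unramified maximal ideal of $B$ whose residue field is a prime field. This follows from Chebotarev's Theorem for schemes, since the other maximal ideals have density zero \cite[Ch.~9]{Se}.
\end{itemize}

\begin{proposition}\label{prop_quotients}
 Let $\Gamma \leq GL_n(\RR)$ be finitely generated and discrete. Let $H_1,\dots,H_k$ be finitely generated subgroups which are not virtually cyclic. Then there is a finite quotient $\pi \colon \Gamma \twoheadrightarrow F$ with $\rr(F) \leq 18n^2$ such that no $\pi(H_i)$ lies in $\dress$.
\end{proposition}
\begin{proof}
 Call a subgroup $L \cong \ZZ^2$ of $\Gamma$ \emph{toral} if it acts on some line in $\CC^n$ by an injective character. If $H_i$ has a toral subgroup, choose one, say $L_i$, with injective character $\omega_i$. Let $B \subset \CC$ be a finitely generated ring containing the matrix entries of $\Gamma$ and the values of the $\omega_i$, and let $\Bbbk$ be its fraction field. After inverting one element, we may assume that $B$ is integrally closed.

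 Let $l>2k$ be an odd prime such that $B$ embeds into $\ZZ_l$ and none of the groups $B^*/\omega_i(L_i)$ has $l$-torsion. There are infinitely many such primes. We will construct a homomorphism
 \begin{equation}\label{eq_hom}
  \Gamma \to GL_n(\ZZ/l^e) \times GL_n(\FF_p) \times GL_n(\FF_{p'}),
 \end{equation}
 with $p$ and $p'$ prime, under which the image of every $H_i$ has a non-cyclic Sylow $l$-subgroup.

 The first factor comes from the embedding $B \subset \ZZ_l$. Suppose that $H_i$ has no toral subgroup. The group $H' := H_i \cap (1+lM_n(\ZZ_l))$ has finite index in $H_i$, and its reductions modulo $l^e$ are $l$-groups. Assume that they are all cyclic. Then the closure of $H'$ is procyclic, so $H' \subset \exp(\ZZ_lY)$ for some $Y \in lM_n(\ZZ_l)$. Thus $H'$ is finitely generated, free abelian and not cyclic. It contains a subgroup $L \cong \ZZ^2$, and $\log h = \lambda(h)Y$ for $h \in L$, where $\lambda \colon L \to \ZZ_l$ is an injective homomorphism.

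 If $Y$ has an eigenvalue $y \neq 0$, then $L$ acts on an eigenvector by the injective character $h \mapsto \exp(\lambda(h)y)$. This character and its eigenspace are defined over the algebraic closure of $\Bbbk$. So $L$ is toral, contrary to our assumption. If $Y$ is nilpotent, then $L$ is unipotent, and the logarithms of its elements are pairwise proportional matrices over $\Bbbk$. Then $L$ lies in a real one-parameter subgroup, which contradicts discreteness. So for all large $e$, the image of $H'$ in $GL_n(\ZZ/l^e)$ is a non-cyclic $l$-group.

 The other two factors deal with the groups $L_i$. By the choice of $l$, the maps $L_i \otimes \FF_l \to B^* \otimes \FF_l$ induced by the $\omega_i$ are injective. Therefore the determinant of
 \[
  (\chi,\chi') \circ \omega_i \colon L_i \otimes \FF_l \to \FF_l^2
 \]
 is a non-zero quadratic polynomial in $(\chi,\chi') \in \operatorname{Hom}(B^*,\FF_l)^2$. The product of these polynomials has degree less than $l$. So we can choose $\chi$ and $\chi'$ for which none of the determinants vanishes.

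 Since $B$ is integrally closed and $[\Bbbk(\mu_l):\Bbbk]$ is prime to $l$, the map $B^* \otimes \FF_l \to \Bbbk(\mu_l)^* \otimes \FF_l$ is injective. By Kummer theory, adjoining the $l$-th roots of all units of $B$ to $\Bbbk(\mu_l)$ gives an extension with Galois group $\operatorname{Hom}(B^*,\mu_l)$. Identify $\mu_l$ with $\FF_l$, and realise $\chi$ as the Frobenius element of a maximal ideal of $B[1/l,\mu_l]$ with residue field $\FF_p$. Modulo this ideal we have $\chi(u) \equiv u^{(p-1)/l}$. So $\chi(u)$ depends only on the image of $u$ under the reduction $B \to \FF_p$. Choose $B \to \FF_{p'}$ in the same way for $\chi'$.

 If $h \in L_i$ becomes trivial in $GL_n(\FF_p) \times GL_n(\FF_{p'})$, then $\omega_i(h)$ reduces to $1$ in both fields, because it is a root of the characteristic polynomial of $h$. So the image of $L_i$ in this product surjects onto $\FF_l^2$. This completes the construction of \eqref{eq_hom}.

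 Take the product of the homomorphisms \eqref{eq_hom} for three primes $l$, and let $F$ be the image of $\Gamma$. Then no $\pi(H_i)$ lies in $\dress$. The kernel of $GL_n(\ZZ/l^e) \to GL_n(\FF_l)$ is an $l$-group, so $F/\Fit(F)$ is a subquotient of a product of nine groups $GL_n(\FF_q)$ with $q$ prime. It remains to see that $\rk(GL_n(\FF_q)) \leq 2n^2$. A $q$-subgroup has order at most $q^{n^2}$. For $p \neq q$, a $p$-subgroup lifts to $GL_n(\CC)$, where it is monomial. It therefore has an abelian normal subgroup of rank at most $n$ whose index divides $n!$, and hence is at most $p^n$. Its rank is thus at most $2n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_poly} and \ref{thm_discrete}]
 For Theorem \ref{thm_discrete}, put $X := X_n$. For Theorem \ref{thm_poly}, embed $\Gamma$ into some $GL_n(\ZZ)$ by the Auslander--Swan Theorem \cite[Ch.~5]{Sg}, and let $X$ be a point. By Theorem \ref{thm_coverable} and Corollary \ref{cor_point}, the action on $X$ is $N$-coverable, where $N = N_n$ in the first case.

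 Given $S$ and $\epsilon$, take $T'$ from Lemma \ref{lem_maps}. Apply Proposition \ref{prop_quotients} to those groups generated by subsets of $T'$ which are not virtually cyclic. This gives $\pi \colon \Gamma \twoheadrightarrow F$. Let $D \leq F$ lie in $\dress$, and put $\Lambda := \pi^{-1}(D)$. A vertex stabiliser of $E_\Lambda$ is contained in $\Lambda$, so all its conjugates have their image in $\dress$. One of these conjugates is generated by a subset of $T'$, and so it is virtually cyclic by the choice of $\pi$.

 Theorem \ref{thm_oliver} provides a finite contractible $F$-simplicial complex $Z$ with isotropy in $\dress$ and of dimension at most $36n^2+8$. Proposition \ref{prop_resolve} now yields a map $Z \times X \to E$ which is $S$-equivariant up to $\epsilon$, where $E$ has virtually cyclic isotropy and dimension less than $(36n^2+9)N$. Since $X$ is a ball of dimension less than $n^2$ or a point, both theorems follow.
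\end{proof}

\begin{lemma}\label{lem_lie}
 Let $\Gamma$ be a discrete subgroup of a virtually connected Lie group $L$. Then for some $m$ there is a homomorphism $\Gamma \to GL_m(\RR)$ with discrete image and virtually solvable kernel.
\end{lemma}
\begin{proof}
 Call a subgroup of a Lie group \emph{small} if the identity component of its closure is solvable. By a theorem of Auslander \cite[Thm.~8.24]{Ra}, small subgroups have small image modulo any closed connected solvable normal subgroup.

 Let $L_1$ be the quotient of $L$ by the radical of $L^0$. The closure $H_1$ of the image of $\Gamma$ in $L_1$ is small. The homomorphism $\Ad \colon L_1 \to \operatorname{Aut}(\mathfrak l_1)$ is open, and its kernel contains the centre $C$ of $L_1^0$ with finite index. Let $J$ be the identity component of the closure of $H_1 \cdot \ker\Ad$. Then $J$ lies in the closure of $(H_1 \cap L_1^0)C$. So its commutator subgroup, which is connected, lies in $H_1^0$. Hence $J$ is solvable and $\Ad(H_1)$ is small.

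 Let $\mathbf G$ be the Zariski closure of $\Ad(H_1)$, and let $\mathbf R$ be its solvable radical. The map $\mathbf G(\RR)/\mathbf R(\RR)^0 \to (\mathbf G/\mathbf R)(\RR)$ is open and has finite kernel. By Auslander's theorem, the image of $H_1$ in $(\mathbf G/\mathbf R)(\RR)$ is therefore small. It is also Zariski dense. So the Lie algebra of its closure is a solvable ideal in a semisimple Lie algebra, and the image is discrete. Finally, embed $\mathbf G/\mathbf R$ into some $GL_m$. The kernel of the resulting representation of $\Gamma$ is an iterated extension of virtually solvable groups, and hence is virtually solvable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_fjc}]
 Strict transfer reducibility with respect to $\vcyc$ implies the conjecture. See \cite{BLR} and \cite[Thm.~A]{Ba1} for $K$-theory, \cite[Thm.~1.1]{BL} for $L$-theory, \cite{ELPUW} for $A$-theory, and \cite[\S 2]{Ba3} for a uniform formulation. The conjecture passes to directed unions. It also holds for a group if it holds for a quotient and for the preimages of all virtually cyclic subgroups of that quotient; see \cite[Sec.~2.3]{BFL} and \cite{ELPUW} for both properties.

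 By Theorem \ref{thm_discrete} and the first property, the conjecture holds for all discrete subgroups of $GL_m(\RR)$. It holds for virtually solvable groups by \cite{We2, KUWW}. Lemma \ref{lem_lie} and the second property now give it for every discrete subgroup $\Gamma$ of a virtually connected Lie group $L$. If $F$ is finite, then $\Gamma \wr F$ is discrete in the virtually connected Lie group $L \wr F$, so wreath products are included.
\end{proof}

\section{A counterexample of unbounded rank}\label{sec_example}

We now prove the second half of Theorem \ref{thm_criterion}. The obstruction is a Helly-type argument of the kind used in \cite{Fa, ABJLMS}. Let $L := A_5$, and let $P_0$ and $P_1$ be distinct Sylow $2$-subgroups. Together they generate $L$.

\begin{lemma}\label{lem_helly}
 Let $k \geq 2$, and let $X$ and $E$ be $L^k$-simplicial complexes. Suppose that $X$ is finite and contractible, that $\dim E \leq \nu$, and that none of the $k$ factors fixes a point of $E$. If there is a continuous map $f \colon X \to E$ which is $L^k$-equivariant up to some $\epsilon<(\nu+1)^{-2}$, then $\nu \geq k-1$.
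\end{lemma}
\begin{proof}
 For $y \in E$, let $\rho(y) \in E$ be the normalisation of
 \[
  \sum_\sigma \max\Big\{ 0,\ \min_{v \in \sigma} y_v - \max_{v \notin \sigma} y_v - \epsilon \Big\} \sum_{v \in \sigma} v,
 \]
 where $\sigma$ runs over the simplices of $E$. This vector is non-zero, because some gap between consecutive coordinates of $y$, listed in decreasing order and followed by $0$, is at least $(\nu+1)^{-2}$. The map $\rho$ is continuous. If $\norm{gy-y} \leq \epsilon$, then $g$ preserves every $\sigma$ which contributes to the sum, so $g$ fixes $\rho(y)$. Hence $\rho f(X^H) \subset E^H$ for all $H \leq L^k$.

 Let $X_{i,j}$ and $E_{i,j}$ be the fixed sets of the copy of $P_j$ in the $i$-th factor. Then $E_{i,0} \cap E_{i,1}$ is empty, and therefore so is $X_{i,0} \cap X_{i,1}$. An intersection of sets $X_{i,j}$ with distinct indices $i$ is the fixed set of a $2$-group, so it is $\FF_2$-acyclic by Smith theory. The functions $t_i := \operatorname{dist}(\cdot,E_{i,1})-\operatorname{dist}(\cdot,E_{i,0})$ define the second map in
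 \[
  \bigcup X_{i,j} \xrightarrow{\ \rho f\ } \bigcup E_{i,j} \longrightarrow \RR^k \setminus \{0\}.
 \]
 The composite sends $X_{i,j}$ into the half-space $\{(-1)^jt_i>0\}$. These half-spaces have the same pattern of empty and acyclic intersections as the $X_{i,j}$. By Mayer--Vietoris, the composite is an $\FF_2$-homology isomorphism. So a subcomplex of $E$ has non-zero homology in degree $k-1$.
\end{proof}

Since $\rr(L^k)=2k$, the case $E=X$ also shows that the bound in Theorem \ref{thm_oliver} cannot be replaced by a sublinear function of the reduced rank.

Our example is a diagonal product in the style of \cite{BZ}. For $i \geq 1$, put
\[
 n_i := 2^{3^i}, \qquad v_i := (n_i,n_i^2) \in \ZZ^2, \qquad B_i := (\ZZ/n_i^3)^2.
\]
Then $v_i$ and $v_j$ have the same image in $B_j$ only if $i=j$. The group $\ZZ^2$ acts on $\Pi := \prod_i L^{B_i}$ by translations. Write $L_{i,y}$ for the factor of $\Pi$ with index $y \in B_i$. For $a \in P_0$ and $x \in \ZZ^2$, let $a_x \in \Pi$ have the entry $a$ at $(i,x)$ for all $i$, and trivial entries elsewhere. For $b \in P_1$, let $b_x$ have the entry $b$ at $(i,x+v_i)$ for all $i$, and trivial entries elsewhere.

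Let $\Gamma \leq \Pi \rtimes \ZZ^2$ be generated by the set $S$ consisting of $\pm e_1$, $\pm e_2$ and all the elements $a_0$ and $b_0$. Let $\cF$ be the family of those subgroups which contain none of the groups $L_{i,y}$.

\begin{proposition}
 With respect to $\cF$, the group $\Gamma$ is a Dress--Farrell--Hsiang group, but it is not combinatorially transfer reducible.
\end{proposition}
\begin{proof}
 The commutator $[a_{v_i},b_0]$ has the entry $[a,b]$ at $(i,v_i)$ and is trivial elsewhere. Since $L$ is simple and is generated by $P_0$ and $P_1$, it follows that $\Gamma$ contains $L_{i,v_i}$, and hence every $L_{i,y}$. Applying Lemma \ref{lem_helly} to products of $\nu+2$ of these groups shows that $\Gamma$ is not combinatorially transfer reducible.

 Given $\epsilon>0$, let $q$ be a product of three distinct primes, each at least $4/\epsilon^2$. For each of the finitely many non-zero homomorphisms $r \colon \ZZ^2 \to \ZZ$ with $\abs{r(e_1)},\abs{r(e_2)} \leq q$, put
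 \[
  \Gamma_r := \langle \ker r,\ a_x,\ b_x \mid a \in P_0,\ b \in P_1,\ \abs{r(x)} \leq q \rangle.
 \]
 The group $\Gamma_r \cap \Pi$ is generated by the listed elements $a_x$ and $b_x$. It can contain $L_{i,y}$ only if generators of both kinds have a non-trivial entry at $(i,y)$. This forces $r(v_i)$ to be congruent modulo $n_i^3$ to an integer in $[-2q,2q]$. But $2q<\abs{r(v_i)}<n_i^3-2q$ for large $i$. So there is $i_0$ such that no $\Gamma_r$ contains a group $L_{i,y}$ with $i>i_0$.

 Let $F$ be the image of $\Gamma$ in $(\ZZ/q)^2 \times \prod_{i \leq i_0} L \wr B_i$. Let $D \leq F$ lie in $\dress$, and let $\Lambda \leq \Gamma$ be its preimage. As $D$ is solvable, $\Lambda$ contains no $L_{i,y}$ with $i \leq i_0$. Thus $\Lambda \cap g\Gamma_rg^{-1} \in \cF$ for all $g \in \Gamma$ and all $r$ as above. For some prime $p$ dividing $q$, the image of $D$ in $(\ZZ/p)^2$ is cyclic. By the pigeonhole principle (cf.\ \cite[Lem.~3.7]{BFL}), there is $r \neq 0$ with $\abs{r(e_1)},\abs{r(e_2)} \leq \sqrt p$ and $r(\Lambda) \subset p\ZZ$. Here we regard $r$ as a homomorphism on $\Gamma$.

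 Define a $\Lambda$-graph as follows. Its vertices are the pairs $(w,C)$, where $w \in p\ZZ$ and $C$ is a component of the subgraph of the Cayley graph spanned by $\{g \mid \abs{r(g)-w}<p\}$. Two vertices are adjacent if their first entries differ by $p$. Write $C_w(g)$ for the component containing $g$. Then
 \[
  g \mapsto \sum_{w \in p\ZZ} \max\{0, 1-\abs{r(g)-w}/p\} \cdot (w,C_w(g))
 \]
 is $(S,2/\sqrt p)$-contracting, and $2/\sqrt p \leq \epsilon$. Suppose that $\gamma \in \Lambda$ fixes $(w,C)$, and let $g \in C$. Then $r(\gamma)=0$, and $g^{-1}\gamma g$ is a word in $S$ whose initial segments all satisfy $\abs{r}<2p \leq q$. Hence $g^{-1}\gamma g \in \Gamma_r$. So the graph has isotropy in $\cF$.
\end{proof}

\appendix
\section{A rank bound in Oliver's theorem}

We prove Theorem \ref{thm_oliver}. The method of attaching cells is Oliver's \cite{Ol}, and the final step with a join is taken from the appendix of \cite{Wi}. The additional point is that the dimension need not increase during the induction. Homology has coefficients in $\FF_p$ unless stated otherwise.

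\begin{lemma}\label{lem_projective}
 Let $W$ be a finite group, and let $Y$ be a finite $W$-CW-complex such that $Y^V$ is acyclic for each non-trivial $p$-subgroup $V$. If the reduced homology of $Y$ is concentrated in one degree, then it is a projective $\FF_p[W]$-module.
\end{lemma}
\begin{proof}
 Projectivity is detected on a Sylow $p$-subgroup $V$, which we may assume to be non-trivial. The union $Y'$ of the fixed sets of the non-trivial subgroups of $V$ is acyclic by Mayer--Vietoris. So the module in question is the only homology group of $C_*(Y,Y')$, which is a bounded complex of free $\FF_p[V]$-modules. Since projective and injective $\FF_p[V]$-modules coincide, this homology group is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_oliver}]
 Set $m := \rr(F)+3$. By \cite[Cor.~2.10]{Wi}, there is a finite contractible $F$-complex $Z$ with isotropy in $\dress$. Let $Y_0$ be a disjoint union with one summand for each equivariant cell $F/H \times D^i$ of $Z$. The summand is $F/H$ if $i$ is even and $F/H \times (S^1 \vee S^1)$ if $i$ is odd. Then $\chi(Y_0^H) = \chi(Z^H)$ for all $H \leq F$. By Smith theory and the Lefschetz formula, this number is $1$ whenever $H$ has a normal $p$-subgroup with cyclic quotient.

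 We go through the conjugacy classes of non-trivial subgroups of prime power order, by decreasing order. For a $p$-group $P$, we will attach finitely many cells of type $F/P$ and of dimension at most $m$ so that the $P$-fixed set becomes $\FF_p$-acyclic. This does not affect the fixed sets of the groups treated earlier. Let $Y$ be the complex obtained just before $P$ is treated, and put $W := N_F(P)/P$. Then $(Y^P)^V$ is acyclic for each non-trivial $p$-subgroup $V \leq W$. A cell of $Y^P$ outside $Y_0$ has a $p$-group $Q \supsetneq P$ as its stabiliser in $F$. Its stabiliser in $W$ is therefore the non-trivial $p$-group $N_Q(P)/P$.

 We claim that $H_m(Y^P)=0$. For $W' \leq W$, let $\cS(W')$ be the order complex of the poset of non-trivial $p$-subgroups of $W'$. By \cite[\S 2]{Qu}, it is homotopy equivalent to the complex of non-trivial elementary abelian $p$-subgroups, and it is contractible if $W'$ has a non-trivial normal $p$-subgroup. If $W' = H/P$ has no such normal subgroup, then the image of $H \cap \Fit(F)$ in $W'$ has order prime to $p$. In that case the $p$-subgroups of $W'$ are isomorphic to subquotients of $F/\Fit(F)$. So in all cases
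 \begin{equation}\label{eq_quillen}
  H_i(\cS(W')) = 0 \qquad \text{for } i \geq \rr(F)+1 = m-2.
 \end{equation}
 Consider the subcomplex
 \[
  B := \bigcup_{V_0 < \dots < V_j} (Y^P)^{V_j} \times [V_0,\dots,V_j] \ \subset\ Y^P \times \cS(W),
 \]
 and let $B_0$ be the part lying over $Y_0^P$. Over an open cell $e$ of $Y^P$, the complex $B$ equals $e \times \cS(W_e)$, and $\cS(W_e)$ is contractible if $e$ is not in $Y_0$. Filtering by the skeleta of $Y^P$ gives $H_*(B,B_0) \cong H_*(Y^P,Y_0^P)$. Filtering by the skeleta of $\cS(W)$ gives $H_*(B) \cong H_*(\cS(W))$. Finally, $B_0$ is a disjoint union of products of a graph with a complex $\cS(W')$. By \eqref{eq_quillen}, both $H_m(B)$ and $H_{m-1}(B_0)$ vanish. Hence $H_m(Y^P,Y_0^P)=0$, and the claim follows because $Y_0$ is a graph.

 Attach cells of type $F/P$ and of dimension at most $m-1$ to make $Y^P$ an $(m-2)$-connected complex. We still have $H_m(Y^P)=0$. So $M := H_{m-1}(Y^P)$ is the only reduced homology group, and it is projective by Lemma \ref{lem_projective}.

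 Let $w \in W$ be a non-trivial element of order prime to $p$, and let $H \leq N_F(P)$ be the preimage of $\langle w \rangle$. The order of $H$ is not a prime power, so $\chi((Y^P)^w) = \chi(Y_0^H) = 1$. Thus the Brauer character of $M$ vanishes at $w$. Projective modules are determined by their Brauer characters, so $M^{\oplus \abs{W}} \cong \FF_p[W]^{\oplus \dim M}$. Taking invariants shows that $\abs{W}$ divides $\dim M$. Then $M$ has the Brauer character of a free module, and hence is free. By the Hurewicz Theorem, a basis of $M$ is represented by spheres. Attaching $m$-cells of type $F/P$ along these spheres makes $Y^P$ acyclic. This completes the induction step.

 After all $P$ have been treated, attach free cells of dimension at most $m$ to make $Y$ an $(m-1)$-connected complex. The module $M := H_m(Y;\ZZ)$ is free over $\ZZ$, and $M/pM$ is projective over $\FF_p[F]$ for every $p$ by Lemma \ref{lem_projective}. Hence $M$ is projective over $\ZZ[F]$ \cite[VI.8]{Br}. The join $Y * Y$ is $2m$-connected and has dimension at most $2m+1$. Its homology in degree $2m+1$ is $M \otimes_\ZZ M$, which is stably free because it is a tensor product of finitely generated projective $\ZZ[F]$-modules \cite[Prop.~C.3]{OS}. So we can attach finitely many free cells of dimensions $2m+1$ and $2m+2$ to obtain a contractible complex.

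 All isotropy groups of this complex lie in $\dress$, and its dimension is at most $2m+2 = 2\rr(F)+8$. By \cite[Prop.~A.4]{OS}, it is $F$-homotopy equivalent to a finite $F$-simplicial complex of the same dimension, whose isotropy groups then also lie in $\dress$.
\end{proof}

\end{document}
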